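\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\title{Phase transitions for the geometric pressure of the infinite horizon Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the geometric potentials $-t\log J^u$, $t>0$, of planar Sinai billiards with infinite horizon. The pressure of the collision map is finite exactly when $t\ge3/5$, and there is a unique, exponentially mixing equilibrium state for $3/5<t<t_*$, where $t_*>1$. The flow has a unique equilibrium state for every $t\in(0,1)$ and a first order phase transition at $t=1$, with a logarithmic correction which we compute. This yields a sharp EKP inequality for the Liouville measure, with modulus $\sqrt{\Delta\log(1/\Delta)}$.
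\end{abstract}

\section{Introduction}

For a hyperbolic system, the geometric pressure at $t$ is the supremum of $h-t\chi$ over invariant measures, where $h$ is the entropy and $\chi$ the positive Lyapunov exponent. For transitive Anosov systems it is analytic in $t$ and is attained by a single measure. Uniqueness can be made quantitative: a measure which misses the supremum by $\Delta$ integrates H\"older functions as the equilibrium state does, up to $O(\sqrt\Delta)$. Estimates of this kind are called EKP inequalities, after Einsiedler, Kadyrov \cite{Kad} and Polo \cite{Po}. R\"uhr and Sarig \cite{RS} proved them for strongly positive recurrent potentials on countable Markov shifts, by Legendre duality between the pressure and a restricted pressure. Iommi, Terhesiu and Todd \cite{ITT} treated suspension flows over Gibbs--Markov maps whose roof has a heavy tail. They expand the pressure of the base, solve an implicit equation for the pressure of the flow, and find that the tail of the roof changes the modulus in the inequality.

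For Sinai billiards even uniqueness is difficult, because of grazing collisions. With finite horizon, Baladi and Demers treated the collision map for $0<t<t_*$, where $t_*>1$ \cite{BD2}, and for $t=0$ under a sparse recurrence condition \cite{BD1}, which Climenhaga and Day \cite{CD} have removed. The case $t=0$ of the flow, again under sparse recurrence, is due to Baladi, Carrand and Demers \cite{BCD}. An approach for maps with singularities and $t$ close to $1$ is given in \cite{CWZ}. With infinite horizon the Liouville measure is well understood \cite{Si,Ch99,SV}, but the map has measures of infinite entropy and infinite exponent \cite{CT}, and the finite horizon theory does not apply. A phase transition was predicted from approximate zeta functions by Dahlqvist \cite{Da}. Demers and Liverani \cite[Problem 8.5]{DL} ask whether uniqueness and further properties can be proved for the infinite horizon flow, for the measure of maximal entropy and for related equilibrium states in a range of $t$.

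In this article we settle the question for the geometric equilibrium states, for every infinite horizon table and every $t>0$. We do not consider $t=0$. Our first result, Theorem~\ref{thm:map}, concerns the collision map. Its pressure is finite if and only if $t\ge3/5$, whatever the table, and the main conclusions of \cite{BD2} hold on $(3/5,t_*)$. Theorem~\ref{thm:flow} shows that the pressure $P(t)$ of the flow is analytic on $(0,1)$, with a unique equilibrium state, which is mixing and satisfies the square root EKP inequality. Theorem~\ref{thm:trans} describes the end of this regime: $P(t)=0$ for $t\ge1$, and
\[
P(1-\eps)=\chi_L\eps+A\chi_L^2\,\eps^2\log(1/\eps)\,(1+o(1))\qquad\text{as }\eps\downarrow0 .
\]
Here $\chi_L$ is the exponent of the Liouville measure and $A$ is an explicit sum over the corridors. Consequently, an invariant measure $\nu$ which misses Pesin's formula by a small amount $\Delta=\chi(\nu)-h(\nu)$ satisfies
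\[
\chi(\nu)-\chi_L\le(1+o(1))\,\chi_L\sqrt{2A\,\Delta\log(1/\Delta)},
\]
and the constant is optimal.

The passage from a Gibbs--Markov base to the flow follows \cite{ITT}; the free flight has the borderline tail exponent $2$. The main work is to construct such a base which sees \emph{every} measure of nearly maximal free energy. We do this without growth lemmas for these measures. Cylinders are convex for two partial orders on the phase space. As a result, a cylinder touching a singularity at its central time is almost determined by one of its halves, and such cylinders have exponentially small total weight. Obtaining a Markov structure from a small boundary is an idea of Hofbauer \cite{Ho} and Buzzi \cite{Bu}. Other inducing schemes for billiards appear in \cite{Y98,Ch99,DK}.

Section~\ref{sec:setup} contains the statements. The base is built in Section~\ref{sec:induce}, long flights are analysed in Section~\ref{sec:refined}, and the theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:appl} gives an application.

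\section{Sinai billiards with unbounded free flight}\label{sec:setup}

\subsection{Thermodynamic formalism for the map and the flow}

The table $Q$ is the torus $\mathbb R^2/\Z^2$ minus finitely many disjoint convex scatterers, with $C^3$ boundaries of curvature $K>0$. We lift it to the plane when convenient. A \emph{corridor} is a maximal open strip free of scatterers. We assume throughout that there is a corridor.

The billiard flow $(F_s)$ on $Q\times S^1$ is continuous once incoming and outgoing vectors are identified. A tangential contact does not deflect the particle, and we do not count it as a collision. The collision map $T$ is then a bijection of $M=\partial Q\times(-\pi/2,\pi/2)$, with the usual coordinates $(r,\vf)$ of \cite{CM}. Let $\tau$ be the time to the next collision and $\tau_{\min}$ the least distance between two scatterers in the plane. Put $\Lambda=1+2\tau_{\min}\min K$ and $\theta=1/\Lambda$.

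The curvature $B$ of the unstable wave front just before a collision is the solution, with values in $[0,1/\tau_{\min}]$, of
\begin{equation}\label{eq:B}
B\circ T=\Big(\tau+\frac{\cos\vf}{2K+B\cos\vf}\Big)^{-1}.
\end{equation}
Along unstable manifolds $T$ expands the length element $\cos\vf\,|dr|$ by
\[
J=J^u=1+\tau(B+2K/\cos\vf)\ge\Lambda .
\]
All measures below are invariant probabilities. Write $\lambda(\mu)=\int\log J\,d\mu$ and, for $t>0$, $u\ge0$,
\[
\bar p(t,u)=\sup_\mu\Big\{h(\mu)-\int(t\log J+u\tau)\,d\mu\Big\},\qquad P_T(t)=\bar p(t,0),
\]
where the supremum is over the measures for which the integral is finite. As in \cite{BD2}, let $t_*=\sup\{t:P_T(t)>-t\log\Lambda\}$.

An ergodic measure $\nu$ of the flow is either \emph{collisionless}, in which case $h(\nu)=0$ and $\chi(\nu)=0$, or the suspension of an ergodic measure $\mu$ of $T$ with $\int\tau\,d\mu<\infty$. In the second case $h(\nu)=h(\mu)/\int\tau\,d\mu$ and $\chi(\nu)=\lambda(\mu)/\int\tau\,d\mu$. Both quantities extend to other measures by ergodic decomposition. We set
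\[
P(t)=\sup\{h(\nu)-t\chi(\nu):\chi(\nu)<\infty\}.
\]
Measures attaining these suprema are \emph{equilibrium states}. The Liouville measures of the map and the flow are $\mu_L$ and $\nu_L$, and $\chi_L=\chi(\nu_L)$.

\subsection{Facts used in the proofs}

\begin{itemize}
\item[(B1)] Where $T$ is smooth, all entries of $DT$ are negative, and $\|DT^nv\|\ge C^{-1}\Lambda^n\|v\|$ if $v=(dr,d\vf)$ has $dr\,d\vf\ge0$. Rays which issue from a point, or tangentially on a given side of a scatterer, reach another scatterer along a strictly increasing curve in $(r,\vf)$, parametrised monotonically by their direction. Time reversal $\vf\mapsto-\vf$ gives the corresponding statements for $T^{-1}$. See \cite[Chapters 2--4]{CM}.

\item[(B2)] The measure $\mu_L$ is mixing and $h(\mu_L)=\lambda(\mu_L)<\infty$. Almost every point of a local unstable manifold has a local stable manifold, and the stable holonomy is absolutely continuous. So the union of these stable manifolds has positive measure. See \cite{Si,Ch06,CM}.

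\item[(B3)] There are finitely many corridors modulo $\Z^2$. A long flight, of length $\tau$, joins scatterers tangent to the two sides of a corridor. It makes an angle $O(1/\tau)$ with the corridor, and $\cos\vf=O(\tau^{-1/2})$ at both ends \cite[Section 4.10]{CM}. If the corridors have widths $d_i$ and periods $L_i$, then (see \cite{NSV})
\begin{equation}\label{eq:A}
\nu_L(\tau>x)\sim\frac Ax,\qquad A=\frac1{\pi\operatorname{area}(Q)}\sum_iL_id_i^2 .
\end{equation}

\item[(B4)] Let $D_n=\{n\le\tau<n+1\}\subset M$. Then $\mu_L(D_n)=O(n^{-3})$. For each $\omega>0$, we have $\mu_L(D_n\cap\{\tau\circ T^j\ge n^{4/5}\})=O(n^{-3-2/45})$ uniformly in $1\le|j|\le\omega\log n$. This is \cite[Lemma 16]{SV}, in the form used in \cite[Section 3]{MPT}.
\end{itemize}
By (B2), $P_T(t)\ge(1-t)\lambda(\mu_L)$, so $t_*>1$.

We also use the following standard theory \cite{MU,Sa}. Consider the two-sided edge shift of a strongly connected graph with finitely many vertices and countably many edges. A function $\Phi$ is \emph{locally H\"older} if, for some $\vartheta<1$ and all $q\ge0$, it varies by at most $C\vartheta^q$ when the coordinates $-q,\dots,q$ are fixed.
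\begin{itemize}
\item[(G)] If $\Phi$ is locally H\"older and $\sum_e\exp\sup_{[e]}\Phi<\infty$, it has a Gibbs measure $m$. Its pressure $\cP(\Phi)$ is the supremum of $h+\int\Phi$ over measures with $\int\Phi>-\infty$. If $\int\Phi\,dm>-\infty$, then $m$ is the only maximiser. After adding a bounded coboundary, which is linear in $\Phi$, we may suppose that $\Phi$ depends only on the future. For a full shift, $e^{\cP(\Phi)}$ is then a simple leading eigenvalue, with a spectral gap, of the transfer operator on bounded H\"older functions.
\end{itemize}

\subsection{Key propositions}

Call $(t,u)$ \emph{admissible} if $\bar p(t,u)>-t\log\Lambda$ and either $t,u>0$, or $t>3/5$ and $u=0$. Fix $\eta\in(0,1]$ and let $\|\psi\|$ be the $\eta$-H\"older norm of $\psi:Q\times S^1\to\mathbb R$.

\begin{prop}\label{prop:induce}
Let $(t,u)$ be admissible and $b=\bar p(t,u)$. There are $\gamma\in(0,1)$ and a set $Y\subset M$, whose first return map $T^\ell$ is Borel isomorphic to a two-sided full shift on countably many symbols, with the following properties. Let $\cJ$, $R$, $\Psi$ be the sums of $\log J$, $\tau$, $\int_0^\tau\psi\circ F_s\,ds$ up to the return, and let $\Phi=-t\cJ-uR-b\ell$.
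\begin{itemize}
\item[(i)] $\ell$ depends only on the zeroth symbol, and its values have greatest common divisor $1$. The functions $\cJ$, $R$, $\Psi$ are locally H\"older, the last with constant $O(\|\psi\|)$.
\item[(ii)] $\sum_e\exp(\gamma\sup_{[e]}\Phi)<\infty$, $\ \ell+\cJ+uR\le C(1+|\Phi|)$, and $\cP(\Phi)=0$.
\item[(iii)] If $\mu$ is ergodic and $\mu(Y)=0$, then $h(\mu)\le\gamma\int(t\log J+u\tau+b)\,d\mu$.
\item[(iv)] Every non-empty open subset of $M$ contains an iterate of a cylinder of $Y$.
\end{itemize}
\end{prop}

At $(t,u)=(1,0)$ the roof $R$ has a heavy tail, and the induced pressure is not twice differentiable in $u$.

\begin{prop}\label{prop:expand}
We have $P_T(1)=0$. For the set $Y$ associated with $(1,0)$, the Gibbs measure $m$ of $-\cJ$ is the normalised restriction of $\mu_L$, and as $\eps,u\downarrow0$,
\[
\frac{\cP(-(1-\eps)\cJ-uR)}{\int R\,dm}=\eps\chi_L-u+Au^2\log(1/u)(1+o(1))+O((\eps+u)^2).
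\]
\end{prop}

\subsection{Main Theorems}

\begin{thm}\label{thm:map}
Let $t>0$. Then $P_T(t)<\infty$ if and only if $t\ge3/5$. On $(3/5,t_*)$ the function $P_T$ is real analytic and there is a unique equilibrium state. It has full support and exponential decay of correlations for H\"older observables.
\end{thm}

\begin{thm}\label{thm:flow}
On $(0,1)$ the function $P$ is positive and real analytic, and there is a unique equilibrium state $\nu_t$. It is mixing and has full support. There is $C=C(t,\eta)$ such that, for every $\nu$ with $\chi(\nu)<\infty$ and every $\psi$,
\[
\Big|\int\psi\,d\nu-\int\psi\,d\nu_t\Big|\le C\|\psi\|\sqrt{P(t)-h(\nu)+t\chi(\nu)} .
\]
\end{thm}

\begin{thm}\label{thm:trans}
\begin{itemize}
\item[(a)] $P(t)=0$ for $t\ge1$. The ergodic equilibrium states are the collisionless measures if $t>1$, and these together with $\nu_L$ if $t=1$.
\item[(b)] $P(1-\eps)=\chi_L\eps+A\chi_L^2\eps^2\log(1/\eps)(1+o(1))$ as $\eps\downarrow0$.
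\item[(c)] For each $C>1$ there is $\Delta_0>0$ such that, if $\chi(\nu)<\infty$ and $\Delta=\chi(\nu)-h(\nu)\le\Delta_0$, then
\[
\chi(\nu)-\chi_L\le C\chi_L\sqrt{2A\,\Delta\log(1/\Delta)} .
\]
For $\nu=\nu_t$ and $C=1$, the ratio of the two sides tends to $1$ as $t\uparrow1$.
\end{itemize}
\end{thm}

\begin{rmk}
As in \cite{ITT}, the inequality in (c) has to be one-sided. Convex combinations of $\nu_L$ and a collisionless measure have $\Delta=0$, and their exponents fill $[0,\chi_L]$.
\end{rmk}

\section{Proof of Proposition~\ref{prop:induce}}\label{sec:induce}

\subsection{Two partial orders}

Cut $\partial Q$ into finitely many open arcs of length at most $\delta$, where $\delta$ is small compared with $\tau_{\min}$ and with the widths and radii of curvature of the scatterers. Each arc $I$ gives a \emph{rectangle} $\bar I\times[-\pi/2,\pi/2]$. A contact of a trajectory with $\partial Q$ is \emph{singular} if it is tangential or occurs at an end of an arc. A point of $M$ is \emph{regular} if its trajectory has no singular contact.

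For a pair $a=(I,I')$ of arcs in the plane, modulo $\Z^2$, let $M_a$ be the set of points leaving $I$ whose next contact is on $I'$, both contacts being non-singular. The alphabet $\cA$ consists of the pairs with $M_a\ne\emptyset$. Put $\tau_a=\sup_{M_a}\tau$. By (B3),
\begin{equation}\label{eq:count}
\#\{a\in\cA:n\le\tau_a<n+1\}\le C .
\end{equation}
For a word $w=w_0\dots w_{n-1}$ let $M_w=\bigcap_iT^{-i}M_{w_i}$ and $U_w=T^nM_w$. These sets are open. We only consider words with $M_w\ne\emptyset$.

For two points of one rectangle, write $(r,\vf)\le_u(r',\vf')$ if $r\le r'$ and $\vf\le\vf'$. Write $(r,\vf)\le_s(r',\vf')$ if $r\le r'$ and $\vf\ge\vf'$. Any two points are related by at least one of these orders. A set is \emph{$u$-convex} if it contains $z$ whenever it contains $x,y$ with $x\le_uz\le_uy$. An \emph{increasing curve} is a connected set totally ordered by $\le_u$. We define \emph{$s$-convex} sets and \emph{decreasing curves} likewise.

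\begin{lemma}\label{lem:convex}
The set $M_w$ is $u$-convex, and on it $T^{|w|}$ preserves or reverses $\le_u$. The set $U_w$ is $s$-convex, and on it $T^{-|w|}$ preserves or reverses $\le_s$.
\end{lemma}

\begin{proof}
By induction and time reversal, it is enough to treat $M_a$, where $a=(I,I')$. Let $x\le_uz\le_uy$ be distinct, with $x,y\in M_a$. Since the scatterer is convex, the three rays are disjoint, except possibly for their base points. The flights of $x$ and $y$, with subarcs of $I$ and $I'$, bound a Jordan domain $D$ within distance $\delta$ of a segment. It is too thin to contain a scatterer, so $\bar D$ meets the scatterers only in the two subarcs. The ray of $z$ starts into $D$. It cannot meet the other two rays or return to $I$. Hence it leaves $\bar D$ through the interior of the subarc of $I'$, into the interior of the scatterer. So $z\in M_a$. In particular the segment $[x,y]$ lies in $M_a$, and (B1) gives $Ty\le_uTx$.
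\end{proof}

Let $X\subset\cA^\Z$ be the set of sequences all of whose finite subwords are words, with shift $\sigma$. The \emph{window} of radius $n$ at $k$ is $x_{[k-n,k+n]}$, and its \emph{cell} is $U_{x_{[k-n,k)}}\cap M_{x_{[k,k+n]}}$. By Lemma~\ref{lem:convex}, the segment joining two points of the cell is either increasing and contained in the second set, or decreasing and contained in the first. So (B1) shows that the cell has diameter at most $C\theta^n$. We may therefore identify regular points with their itineraries, which are dense in $X$. Moreover,
\begin{equation}\label{eq:var}
r,\ \vf,\ \tau,\ B,\ \log(J\cos\vf)\quad\text{vary by at most }C\theta^n\text{ when }x_{[-n,n]}\text{ is fixed}.
\end{equation}
Indeed, the right side of \eqref{eq:B} is uniformly Lipschitz in $(\tau,K,\cos\vf)$, and its derivative in $B$ is $J^{-2}\le\theta^2$. Also $J\cos\vf=\cos\vf+\tau(2K+B\cos\vf)$ has a uniformly Lipschitz logarithm. These functions, and $1/J$, thus extend continuously to $X$.

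\begin{lemma}\label{lem:cross}
In one rectangle, let $U$ be $s$-convex and $S$ be $u$-convex. Let $W\subset U$ be an increasing curve which meets $S$ and has points outside $S$ on both sides of $W\cap S$. Let $V\subset S$ be a decreasing curve which meets $U$ and has points outside $U$ on both sides of $V\cap U$. Then $W\cap V\ne\emptyset$.
\end{lemma}

\begin{proof}
Take $x\in W\cap S$ and $y\in V\cap U$. We may assume that $W$ has endpoints $x^-\le_ux^+$ outside $S$, and that $V$ has endpoints $y^-\le_sy^+$ outside $U$. Extend the curves by half-lines of slopes $1$ and $-1$. The extensions meet at some $z$. Suppose that $z\notin W$. After a reflection in a diagonal we may assume $x^+\le_uz$. Then $z\notin V$, since otherwise $x\le_ux^+\le_uz$ would give $x^+\in S$. After a reflection in the other diagonal we may also assume $y^+\le_sz$. Hence $\vf(x^+)\le\vf(y^+)$. If $r(x^+)\le r(y^+)$, then $x\le_ux^+\le_uy^+$ and $x^+\in S$. Otherwise $y\le_sy^+\le_sx^+$ and $y^+\in U$. Both are impossible. So $z\in W$, and by symmetry $z\in V$.
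\end{proof}

For regular $x$ put $W^u(x)=\bigcap_nU_{x_{[-n,0)}}$ and $W^s(x)=\bigcap_nM_{x_{[0,n)}}$. By (B1) and Lemma~\ref{lem:convex}, distinct points $y,y'\in W^u(x)$ are never $s$-related. Let $E_n$ be the box of points lying between $T^{-n}y$ and $T^{-n}y'$ for $\le_u$. The sets $T^nE_n\subset U_{x_{[-n,0)}}$ are nested continua containing $y$ and $y'$. Hence $W^u(x)$ is a point or a strictly increasing curve. In the second case it is a local unstable manifold. The symmetric statement holds for $W^s(x)$.

Call a regular point $x$ \emph{thick} if, for every $j\in\Z$,
\begin{itemize}
\item for some $i<j$, the curve $W^u(T^ix)$ leaves $M_{x_{[i,j)}}$ on both sides of $T^ix$;
\item for some $i>j$, the curve $W^s(T^ix)$ leaves $U_{x_{[j,i)}}$ on both sides of $T^ix$.
\end{itemize}
The first condition depends only on $x_{(-\infty,j)}$ and persists when $j$ increases, and symmetrically for the second. So a regular point is thick if it has the remote past of one thick point and the remote future of another.

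\begin{lemma}\label{lem:thick}
Let $\mu$ be ergodic for $T$, with $\lambda(\mu)<\infty$ and $h(\mu)>0$. Then $\mu$-almost every point is thick, and $h(\mu)\le\lambda(\mu)$.
\end{lemma}

\begin{proof}
Only countably many trajectories have two singular contacts. This is clear if there is no collision between two consecutive ones. Otherwise, by (B1), such a collision lies on one of countably many strictly increasing curves and on one of countably many strictly decreasing curves. By recurrence, an ergodic measure which is not carried by regular points is therefore periodic. So $\mu$ is carried by regular points.

Since $\int\log\tau\,d\mu<\infty$, the generating partition $\{M_a\}$ has finite entropy by \eqref{eq:count}. The ergodic theorem gives
\begin{equation}\label{eq:cond}
-\tfrac1n\log\mu\big(x_{[0,n)}\mid x_{(-\infty,0)}\big)\to h(\mu)\quad\text{almost everywhere}.
\end{equation}
Thus the conditional measures on the sets $W^u(x)$ have no atoms, and almost no $x$ is an endpoint of $W^u(x)$. The diameter of $W^u(x)\cap M_{x_{[0,n)}}$ tends to $0$. So for some $n$, with positive probability $W^u(x)$ leaves $M_{x_{[0,n)}}$ on both sides. Ergodicity and time reversal give thickness.

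Next, $\log\cos\vf$ is integrable, so $\sum_k\theta^k/\cos\vf(T^{-k}x)<\infty$ almost everywhere. For $y\in W^u(x)$ and $k\ge1$, the functions in \eqref{eq:var} differ at $T^{-k}x$ and $T^{-k}y$ by at most $C\theta^kd(x,y)$. Write $J_n=\prod_{k<n}J\circ T^k$ and measure length by $\cos\vf\,|dr|$. It follows that there are $c>0$ and a set $E$ of positive measure such that, for $x\in E$, the curve $W^u(x)$ contains an arc of length $c$ on which $J_n\circ T^{-n}\le2J_n(T^{-n}x)$ for all $n$. If $T^nx\in E$ and $J_n(x)\le e^{n(\lambda(\mu)+\eps)}$, then $W^u(x)\cap M_{x_{[0,n)}}$ has length at least $\frac c2e^{-n(\lambda(\mu)+\eps)}$. Each curve $W^u$ contains at most $Ce^{n(\lambda(\mu)+\eps)}$ such pieces. By \eqref{eq:cond}, $\mu(E)\le o(1)+Ce^{n(\lambda(\mu)-h(\mu)+2\eps)}$ for every $\eps>0$. Hence $h(\mu)\le\lambda(\mu)$.
\end{proof}

\begin{lemma}\label{lem:connect}
Let $x,y$ be thick. For every large $n$ there is a thick $z$ with $z_i=x_i$ for $i<0$ and $z_{n+i}=y_i$ for $i\ge0$.
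\end{lemma}

\begin{proof}
Apply (B2) to the non-trivial curve $W^u(x)$, discarding the countably many points of it whose future meets an end of an arc. By the Borel--Cantelli lemma, a $\mu_L$-typical orbit is at distance at least $\theta^{k/2}$ from the ends of the arcs at all large times $k$. Its itinerary therefore eventually agrees with that of any point of its local stable manifold. Hence there is a word $p$ with the following property: if $W=T^{|p|}(W^u(x)\cap M_p)$, then the set $E$ of points having the same future itinerary as a point of $W$ has positive measure. In the same way $W^s(y)$ gives a decreasing curve $V$, and a set $E'$ of positive measure whose points have the past itinerary of a point of $V$. It suffices to find, for all large $n$, a word $p'$ of length $n$ with $T^n(W\cap M_{p'})\cap V\ne\emptyset$.

Write $n=k+l$ with $|k-l|\le1$. By mixing, $\mu_L(T^kE\cap T^{-l}E')$ is bounded below for large $n$. Let a point of this set have itinerary $v$ on $[-k,0)$ and $w$ on $[0,l)$. Then the increasing curve $W_v=T^k(W\cap M_v)\subset U_v$ meets $M_w$, and the decreasing curve $V_w=T^{-l}(V\cap U_w)\subset M_w$ meets $U_v$. For fixed $v$ the sets $W_v\cap M_w$ are disjoint intervals. So the hypothesis of Lemma~\ref{lem:cross} on $W_v$ fails for at most two such $w$. Likewise, the hypothesis on $V_w$ fails for at most two $v$ for each $w$.

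Let $h=h(\mu_L)$. By the Shannon--McMillan theorem, outside a set of measure $o(1)$, each of $v$ and $w$ takes at most $e^{2nh/3}$ values and $\mu_L(M_{vw})\le e^{-5nh/6}$. So the exceptional pairs have measure $o(1)$, and Lemma~\ref{lem:cross} applies to some pair. Take $p'=vw$.
\end{proof}

\subsection{Weights and bad windows}

Let $p\le p'$ be the numbers $\tau_{x_{-1}},\tau_{x_0}$ in increasing order. By (B3), $\cos\vf\le C(p')^{-1/2}$. Also $\cos\vf\le C/p$, because if both flights are long then they follow the same corridor direction to within $O(1/p)$. We modify $J$ by a coboundary, setting $\hat J=J\,(\tau_{x_0}/\tau_{x_{-1}})^{1/3}$. Since $1/J\le C\cos\vf/\tau_{x_0}$, we get
\begin{equation}\label{eq:hatJ}
1/\hat J\le C\tau_{x_0}^{-5/3}\min\{y^{1/3},y^{-1/6}\}\le C\tau_{x_0}^{-5/3},\qquad y=p'/p^2 .
\end{equation}
It follows that $\prod_{k<n}\hat J\circ\sigma^k\ge C^{-1}\Lambda^n$, and that $\log\hat J$ and $\log J$ have the same integrals.

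Fix an admissible pair $(t,u)$. Put
\[
g=e^{-b}\hat J^{-t}e^{-u\tau},\qquad G(w)=\sup_{x\in X\cap[w]}\prod_{k<|w|}g(\sigma^kx),\qquad Z_n=\sum_{|w|=n}G(w).
\]
The function $G$ is submultiplicative. By \eqref{eq:count} and \eqref{eq:hatJ}, there is $\gamma_0<1$ with
\begin{equation}\label{eq:sum}
G(a)\le C/\tau_a,\qquad\sum_{a\in\cA}G(a)^{\gamma_0}<\infty .
\end{equation}
For now we define $b$ by the requirement that $\frac1n\log Z_n\to0$. Then $Z_n\ge1$.

Let $\mu$ be ergodic on $X$ with $\int\log g\,d\mu>-\infty$, and let $\mathcal W_n$ be sets of words of length $n$ with $\mu(\mathcal W_n)\to1$. The Shannon--McMillan and ergodic theorems give, for $\gamma>0$,
\begin{equation}\label{eq:SM}
h(\mu)+\gamma\int\log g\,d\mu\le\limsup_n\frac1n\log\sum_{w\in\mathcal W_n}G(w)^\gamma .
\end{equation}
By admissibility, $\bar p(t,u)$ is approached by ergodic measures of positive entropy. These live on $X$ by Lemma~\ref{lem:thick}, so $b\ge\bar p(t,u)$. Thus
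\begin{equation}\label{eq:sup}
G(w)\le Ce^{-c_0|w|},\qquad c_0=b+t\log\Lambda>0 .
\end{equation}
The next lemma adapts Misiurewicz's proof of the variational principle.

\begin{lemma}\label{lem:max}
There is an ergodic measure $\mu_*$ on $X$ with $h(\mu_*)=-\int\log g\,d\mu_*\in[c_0,\infty)$.
\end{lemma}

\begin{proof}
For a distribution $\pi$ on words of length $k$, let $H(\pi)=\sum_w\pi(w)\log(G(w)/\pi(w))$. Then $\log Z_k-H$ is the relative entropy with respect to $\pi_k=G/Z_k$. So $H$ is concave, and its superlevel sets are compact in $\ell^1$. It is also subadditive when words are split into blocks.

Split words of length $n$ into blocks of length $k$ in each of the $k$ possible phases. If $\pi_{n,k}$ is the average of the $k$-block marginals of $\pi_n$, we obtain
\[
0\le kH(\pi_n)\le(n-k+1)H(\pi_{n,k})+C_k .
\]
A diagonal limit is an invariant measure $\mu$ on $X$, all of whose block marginals have $H\ge0$. For $k=1$, \eqref{eq:sum} gives $H(\pi)\le C+(1-\gamma_0)\sum\pi(a)\log G(a)$. So $\log\tau$ is $\mu$-integrable, and the partition into symbols has finite entropy.

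Let $g_q(x)$ be the supremum of $g$ over sequences agreeing with $x$ on $[-q,q]$. Dividing $H\ge0$ by $k$ and letting $k\to\infty$ gives $h(\mu)+\int\log g_q\,d\mu\ge0$. As $g_q\downarrow g$, the same holds for $g$, and then for some ergodic component $\mu_*$. We conclude by \eqref{eq:SM} and \eqref{eq:sup}.
\end{proof}

The following is a version of Bunimovich's complexity bound.

\begin{lemma}\label{lem:complex}
A point $\xi$ of a rectangle lies in $\overline{M_w}$ for at most $Cn^3L^2$ words $w$ of length $n$ with all $\tau_{w_i}\le L$. The same holds for $\overline{U_w}$.
\end{lemma}

\begin{proof}
Take $y_j\in M_w$ tending to $\xi$. After a small perturbation and passing to a subsequence, for each $0\le i\le n$ the points $T^iy_j$ converge to some $\xi_i$ from within a fixed open quadrant at $\xi_i$. By continuity of the flow, the $\xi_i$ are among the $O(nL)$ contacts of the trajectory of $\xi$ up to time $nL$. Say that $i$ has type $u$ or $s$ according to the order which relates its quadrant to $\xi_i$.

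If $i<n$ has type $u$, then $T^iy_j$ and $T^iy_{j'}$ are $u$-related for $j'\gg j$. So are their images, and hence $i+1$ has type $u$. Thus there is $k\in[-1,n]$ such that the type is $s$ exactly for $i\le k$. By $u$-convexity, at most one set $M_{w'}$ with $|w'|$ given accumulates at a point from a given quadrant of type $u$. The same holds for the sets $U_{w'}$ and type $s$. So $w$ is determined by $k$, the contacts $\xi_k$ and $\xi_{k+1}$, and their rectangles and quadrants. If $k=-1$ or $k=n$, only one contact is needed.
\end{proof}

Fix $0<\alpha<\min\{c_0/4,\frac\eta2\log\Lambda\}$. A window $vaw$, with $|v|=|w|=n$, is \emph{bad} if at least one of the following holds:
\begin{itemize}
\item[(1)] $\tau_a>e^{\alpha n}$;
\item[(2)] its cell contains a point with $\cos\vf<\theta^{n/2}$;
\item[(3)] the closure of its cell is not contained in $M_a$.
\end{itemize}
A smaller window with the same centre as a bad window is also bad.

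\begin{lemma}\label{lem:bad}
There is $c_1>0$ such that the bad windows of length $k$ have total $G$-weight at most $Ce^{-c_1k}$.
\end{lemma}

\begin{proof}
Let $k=2n+1$, and recall that $Z_n$ is subexponential. By \eqref{eq:sum}, the symbols with $\tau_a>e^{\alpha n}$ have total weight $O(e^{-(1-\gamma_0)\alpha n})$. So we may discard all windows containing such a symbol in any position. This disposes of case (1) and leaves finitely many windows.

In case (2) we have $\cos\vf\le C\theta^{n/2}$ on the whole cell, so the central factor $g$ is at most $C(\theta^{n/2}e^{\alpha n/3})^t\le C\theta^{tn/4}$. It is then also at most $CG(a)^{\gamma_0}\theta^{(1-\gamma_0)tn/4}$, and we can sum over $v$, $a$ and $w$.

For case (3), fix $a=(I,I')$. For each window choose one limit $(\xi,\xi')$ of pairs $(y,Ty)$, with $y$ in the cell and $\xi\notin M_a$. Then $\xi\in\overline{U_v}$ and $\xi'\in\overline{M_w}$. The limiting segment from $\bar I$ to $\bar I'$ contains an end of $I$ or $I'$, or is tangent to a scatterer. Sort the windows into $O(\tau_a)$ classes according to this end, or to this scatterer and the side of the tangency.

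Within a class, the segment is determined by its direction $\omega$, which ranges in a short interval. By (B1), as $\omega$ increases $\xi$ moves monotonically, either along a strictly decreasing curve or along a side of its rectangle. Similarly, $\xi'$ moves along a strictly increasing curve or a side. We claim that
\begin{equation}\label{eq:between}
\text{if three windows have }\omega_1<\omega_2<\omega_3\text{ and }v_1=v_3,\text{ then }v_2=v_1,
\end{equation}
and likewise for $w$. Indeed, we can choose $y_i\in U_{v_i}$ near the corresponding points $\xi$ so that $y_2$ lies between $y_1$ and $y_3$ for $\le_s$. On a strictly decreasing curve this is automatic. On a side, the distances of the $y_i$ to that side are positive and can be taken as small as we like, so they can be put in the required order. Now $s$-convexity gives $y_2\in U_{v_1}$, which proves the claim.

It follows that the direction $\omega$ of a window $vaw$ is one of the two largest directions occurring with $v$, or one of the two largest occurring with $w$. Otherwise there are $\omega<\omega_1<\omega_2$ occurring with $v$ and $\omega<\omega_1'<\omega_2'$ occurring with $w$, and, say, $\omega_1\le\omega_1'$. By \eqref{eq:between}, a window with first half $v$ and direction $\omega_1$ has second half $w$. This is absurd, because $vaw$ was given the direction $\omega$.

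So one half of the window leaves at most two choices of $(\xi,\xi')$. By Lemma~\ref{lem:complex}, it leaves $O(n^3e^{2\alpha n})$ choices of the other half. By \eqref{eq:sup}, the total weight is at most $C\sum_aG(a)\,e^{\alpha n}Z_n\,n^3e^{2\alpha n}e^{-c_0n}$, which is exponentially small.
\end{proof}

Given $N$, let $\cC_n$ be the set of words of length $n$ in which at least half of the positions are covered by subwords that are bad windows of radius at least $N$.

\begin{lemma}\label{lem:cover}
There are $N\ge1$, $\gamma<1$ and $c_2>0$ such that $\sum_{w\in\cC_n}G(w)^\gamma\le Ce^{-c_2n}$.
\end{lemma}

\begin{proof}
A word of $\cC_n$ contains disjoint bad windows of radius at least $N$ with total length $k\ge n/4$. For $\kappa=c_1/8$ we have $\kappa n\le-\kappa(n-k)+7\kappa k$. Hence, with $Z_0=1$,
\[
\sum_ne^{\kappa n}\sum_{w\in\cC_n}G(w)\le\sum_{q\ge1}\Big(\sum_{j\ge0}Z_je^{-\kappa j}\Big)^{q+1}\Big(\sum_{j>2N}Ce^{-\kappa j}\Big)^q .
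\]
This is finite for large $N$. Also $\sum_{|w|=n}G(w)^{\gamma_0}\le C^n$ by \eqref{eq:sum}. H\"older's inequality gives the result for $\gamma$ close to $1$.
\end{proof}

\subsection{The inducing scheme}

Fix this $N$. For $x\in X$, let $n_k(x)\le\infty$ be the least radius of a window at $k$ which is not bad. All the $n_k(x)$ are finite if and only if $x$ is regular: by (3), finiteness says that the cells at $k$ shrink to a point of $M_{x_k}$. Call $j$ a \emph{cut} of $x$ if
\[
n_k(x)\le N+|k-j|\qquad\text{for all }k\in\Z,
\]
and call $x_{[j-N,j+N]}$ its \emph{label}. By (1) there are finitely many labels. If $j$ is a cut, then the numbers $n_k$ with $k\le j$ are determined by $x_{(-\infty,j+N]}$. So are the earlier cuts, since for these the conditions with $k\ge j$ hold automatically. The symmetric statement holds for the future.

\begin{lemma}\label{lem:glue}
Let $x,y$ be thick and have a cut at $0$ with the same label. Then there is a thick $z$ with the past of $x$ and the future of $y$. Its cuts are the non-positive cuts of $x$ and the non-negative cuts of $y$.
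\end{lemma}

\begin{proof}
Let $U=U_{x_{[-N,0)}}$ and $S=M_{x_{[0,N]}}$. We show that $W^u(x)$ leaves $S$ on both sides of $x$. Suppose that one side is contained in $S$. Choose $i<0$ such that $W^u(T^ix)$ leaves $M_{x_{[i,0)}}$ on both sides. On the side corresponding to ours, the points in $M_{x_{[i,0)}}$ form a half-open arc $[T^ix,e)$, with $e\in W^u(T^ix)$. This arc is mapped into $S$ by $T^{-i}$. Hence its points, placed at time $i$, all have the itinerary $x_{(-\infty,N]}$. Let $k\in[i,0)$ be least with $T^{k-i}e\notin M_{x_k}$. This point is in the closure of the cell of the window of radius $N+|k|$ at $k$. That window is therefore bad, which contradicts the cut at $0$.

Condition (3) is invariant under time reversal, since it says that the cell is not relatively compact in $M_a$. So $W^s(y)$ leaves $U$ on both sides of $y$. Lemma~\ref{lem:cross} gives $z\in W^u(x)\cap W^s(y)$. The remaining claims follow from the remarks after the definitions of thick points and of cuts.
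\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induce}]
\emph{Measures without cuts.} Let $\mu$ be ergodic on $X$, with $\int\log g\,d\mu>-\infty$, and suppose that almost no sequence has a cut. Then almost surely each position is covered by a bad window of radius at least $N$. For large $L$, with probability more than $3/4$ one of these has length at most $L$. So $\mu(\cC_n)\to1$, and \eqref{eq:SM} and Lemma~\ref{lem:cover} give
\begin{equation}\label{eq:gap}
h(\mu)\le-\gamma\int\log g\,d\mu .
\end{equation}
The measure $\mu_*$ violates \eqref{eq:gap}. So it has cuts, and is carried by regular points. It follows that $b=\bar p(t,u)$.

\emph{The graph.} Take the labels as vertices. As edges, take the words $x_{[i-N,j+N]}$, where $i<j$ are consecutive cuts of a thick point; such an edge has length $j-i$. By Lemma~\ref{lem:glue}, every finite path is realised by consecutive cuts of a thick point. Hence a bi-infinite path defines a sequence in $X$. Its numbers $n_k$ can be read from the edges, so it is regular and its cuts are exactly the junctions. In particular, it determines the path.

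\emph{Distortion.} Consider two paths which share an edge $e$ and $q$ further edges on each side. At a position in $e$ at distance $d$ from the nearest end, they agree on the window of radius $N+d+q$, and the window of radius $N+d$ is not bad. By \eqref{eq:var}, (1) and (2), the values of $\tau$ and $\log J$ there differ by $O(\theta^{q+d/2})$. The integrals of $\psi$ along the flight differ by $O(\|\psi\|e^{\alpha d}\theta^{\eta(q+d)})$. These bounds are summable in $d$. So the sums over an edge are locally H\"older. This includes the sum $\Phi_0$ of $\log g$.

\emph{Summability.} Let $i<j$ be consecutive cuts. A time $l\in(i,j)$ is not a cut, so the window of radius $N+|k-l|$ at some $k$ is bad. As $i$ and $j$ are cuts, $k\in(i,j)$ and this window lies in $[i-N,j+N]$. So all but finitely many edges belong to $\bigcup_n\cC_n$. Within distance $N$ of a cut, $g$ is bounded below, by (1) and (2). Thus $e^{\Phi_0}\le CG(e)$ on $[e]$, and Lemma~\ref{lem:cover} gives
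\begin{equation}\label{eq:edges}
\sum_e\exp(\gamma\sup\nolimits_{[e]}\Phi_0)<\infty .
\end{equation}

\emph{Connectedness.} Let $x,y$ be thick, each with a cut at $0$. By Lemma~\ref{lem:connect}, for all large $n$ some thick $z$ agrees with $x$ on $(-\infty,N]$ and with $\sigma^{-n}y$ on $[n-N,\infty)$. For $k\le0$ and $k\ge n$, the numbers $n_k(z)$ are those of $x$ and of $\sigma^{-n}y$. The finitely many others are finite. So in the remote past $z$ has the cuts and edges of $x$, and in the remote future it has those of $\sigma^{-n}y$.

Consequently, all edges which some thick point uses infinitely often in both directions lie in one strongly connected component $\Gamma$. By Lemma~\ref{lem:thick} and recurrence, $\Gamma$ carries every ergodic measure with cuts, $h>0$ and $\lambda<\infty$. In particular it carries $\mu_*$. Fix a vertex $o$ visited by a $\mu_*$-typical point $x$, with a cut labelled $o$ at $0$.

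\emph{The full shift.} Apply (G) to $\Phi_0$ on $\Gamma$. By \eqref{eq:sup}, a measure with $\int\Phi_0>-\infty$ has finite mean edge length, and so projects to $X$. Hence $\cP(\Phi_0)\le0$ by \eqref{eq:SM}. Under the Gibbs measure, given any finite path, the probability of reaching $o$ in a bounded number of further steps is bounded below. So $\sum\exp\sup(\sum\Phi_0)$, taken over the paths of $q$ edges in $\Gamma$ with no interior visit to $o$, decays exponentially in $q$. By \eqref{eq:edges} and H\"older's inequality, this remains true for $\gamma\Phi_0$ after we increase $\gamma<1$. The argument for \eqref{eq:SM}, applied to paths, then extends \eqref{eq:gap} to the ergodic measures carried by $\Gamma$ which avoid $o$.

Let $Y$ be the set of bi-infinite concatenations of first return loops at $o$. The coboundary in $\hat J$ vanishes over a loop, so the sum of $\log g$ over a loop is $\Phi$. We have just proved the summability in (ii). The inequality in (ii) follows from $\Phi\le C-c_0\ell$. We have also proved (iii), which is trivial when $h(\mu)=0$ or the integral is infinite. As before $\cP(\Phi)\le0$, and equality holds because $\mu_*(Y)>0$ by (iii). Summing the distortion bounds over the edges of a loop gives the regularity in (i).

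Finally, connect $x$ to itself as above. A common divisor of the lengths of the loops must divide every large $n$, so it is $1$. An open set contains the cell of a window of a $\mu_L$-typical point, which is thick. Using Lemma~\ref{lem:connect} twice, we connect $x$ to itself through that window. So the window occurs in a finite concatenation of loops, which proves (iv).
\end{proof}

\section{Refined estimates for long flights}\label{sec:refined}

\subsection{The threshold $3/5$}

\begin{lemma}\label{lem:threshold}
$P_T(3/5)<\infty$, and $P_T(t)=\infty$ for $0<t<3/5$.
\end{lemma}

\begin{proof}
Fix $x_{-1}=a'$. By \eqref{eq:count} and \eqref{eq:hatJ}, the sum over $x_0$ of $\sup\hat J^{-3/5}$ is at most $C\sum_nn^{-1}\min\{y^{1/5},y^{-1/10}\}$. Here $y=n/\tau_{a'}^2$ if $n\ge\tau_{a'}$, and $y=\tau_{a'}/n^2$ otherwise. Summing over dyadic blocks shows that this is bounded independently of $a'$. For $\mu$ as in Lemma~\ref{lem:thick}, $h(\mu)$ is at most the conditional entropy of $x_0$ given $x_{-1}$. Jensen's inequality gives $h(\mu)\le C+\frac35\lambda(\mu)$, which proves the first claim.

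For the second we use orbits that zigzag along a corridor, as in \cite{CT}. Choose a periodic row of scatterers tangent to each side. Let $\beta>0$ be small and then $n$ large. Take any integers $k_i\in[n,2n]$ for even $i$ and $k_i\in[\beta n^2,2\beta n^2]$ for odd $i$. Let $O_i$ lie alternately in the two rows, with $O_{i+1}$ lying $k_i$ periods beyond $O_i$, up to a fixed offset.

Given points $q_i\in\partial O_i$ in fixed small arcs about the points of tangency, let $q_i'\in\partial O_i$ be the point whose outer normal bisects the directions from $q_i$ to $q_{i-1}$ and $q_{i+1}$. The map $(q_i)\mapsto(q_i')$ has Lipschitz constant $O(1/n)$ in the supremum norm, and its values are within $O(1/n)$ of the points of tangency. So it has a unique fixed point. This is a broken line which obeys the law of reflection. Its vertices are within $O(n^{-2})$ of the corridor and its slopes are at least $1/(C\beta n^2)$, with constants independent of $\beta$. Each segment is therefore inside the corridor except within $O(\beta)$ of its ends. For small $\beta$ it meets no other scatterer, and we have an orbit.

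Along this orbit $\cos\vf\ge1/(Cn)$, so $J\le Cn^2$ and $J\le Cn^3$ alternately. Choose the $k_i$ independently and uniformly, and the parity at random. The resulting measure has $h-t\lambda\ge\frac12(3-5t)\log n-C$. Now let $n\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:expand}}

Lemma~\ref{lem:thick} and (B2) give $P_T(1)=0$, so $\Phi=-\cJ$. By Proposition~\ref{prop:induce}(iii), $\mu_L(Y)>0$, and by (G) the normalised restriction of $\mu_L$ is $m$. By (ii), $\ell$ and $\cJ$ have exponential moments. Extend $\ell$ to almost all of $M$ as the length of the current loop. Write $\tau_i=\tau\circ T^i$. Since $R^{3/2}\le\ell^{1/2}\sum_{i<\ell}\tau_i^{3/2}$ and $\tau\in L^q(\mu_L)$ for $q<2$, Kac's formula and H\"older's inequality give $R\in L^{3/2}(m)$.

\begin{lemma}\label{lem:crossterms}
$\int\sum_{0\le i<j<\ell}\tau_i\tau_j\,dm<\infty$.
\end{lemma}

\begin{proof}
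By Kac's formula it suffices to bound $\int\tau S\,d\mu_L$, where $S(x)$ is the sum of the other flights of the current loop which are no longer than $\tau(x)$. Choose $\omega$ so that $\int_{\ell>\omega\log n}\ell\,d\mu_L=O(n^{-4})$. The part of $D_n$ where $\ell>\omega\log n$ then contributes $O(n^{-2})$. On the rest of $D_n$ we use (B4). The part where all the other flights are shorter than $n^{4/5}$ contributes $O(n^{-6/5}\log n)$. The remaining part contributes $O(n^{-1-2/45}\log^2n)$. All three bounds are summable.
\end{proof}

We now expand the leading eigenvalue as in \cite{ITT}. Let $\cL$ be the normalised transfer operator of $m$. Let $V=V_1-uR$ be the one-sided version of $\eps\cJ-uR$, so that $V_1-\eps\cJ$ is a coboundary of size $O(\eps+u)$. By the Gibbs property and the uniform local H\"older bounds, the operator $f\mapsto\cL((e^V-1)f)$ has norm at most
\[
C(\eps+u)\sum_em[e]\,\sup_{[e]}\big((1+\cJ+R)e^{\eps\cJ}\big)=O(\eps+u).
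\]
So the leading eigenfunction $f$ of $\cL(e^V\cdot)$, normalised by $\int f\,dm=1$, is $1+O(\eps+u)$ uniformly. Hence
\[
e^{\cP(-\cJ+V)}=\int e^V\,dm+\int(e^V-1)(f-1)\,dm=\int e^V\,dm+O((\eps+u)^2).
\]
Write $e^V=e^{-uR}+(e^{V_1}-1)+(e^{V_1}-1)(e^{-uR}-1)$. The last term has integral at most $u\|e^{V_1}-1\|_3\|R\|_{3/2}$ in absolute value. With $\rho(x)=e^{-x}-1+x$, we get
\begin{equation}\label{eq:eig}
\cP(-\cJ+V)=\eps\int\cJ\,dm-u\int R\,dm+\int\rho(uR)\,dm+O((\eps+u)^2).
\end{equation}
For $x,y\ge0$ we have $0\le\rho(x+y)-\rho(x)-\rho(y)\le xy$. By Lemma~\ref{lem:crossterms}, we may replace $\rho(uR)$ by $\sum_{i<\ell}\rho(u\tau_i)$ at the cost $O(u^2)$. Since $\rho(u\tau)=\int_0^\tau u(1-e^{-us})\,ds$, Kac's formula and \eqref{eq:A} give
\[
\frac{\int\sum_{i<\ell}\rho(u\tau_i)\,dm}{\int R\,dm}=u\int(1-e^{-u\tau})\,d\nu_L=u^2\int_0^\infty e^{-ux}\nu_L(\tau>x)\,dx\sim Au^2\log(1/u).
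\]
Dividing \eqref{eq:eig} by $\int R\,dm$ completes the proof.\qed

\section{Proofs of the main results}\label{sec:proofs}

We shall use the following consequence of Proposition~\ref{prop:induce}(ii) and (G). Consider complex perturbations of $\Phi$ which have bounded local H\"older constants and are dominated by a small multiple of $1+|\Phi|$. The series defining the transfer operator converges uniformly for these. So the operator, and hence $\cP$, depends analytically on the perturbation. Each small real perturbation is integrable for its own Gibbs measure.

\subsection{Proof of Theorem~\ref{thm:map}}

The first claim follows from Lemma~\ref{lem:threshold}, as $P_T$ is decreasing. Let $t_0\in(3/5,t_*)$, $b=P_T(t_0)$, and apply Proposition~\ref{prop:induce} at $(t_0,0)$. By the implicit function theorem, the equation $\cP(-t\cJ-p\ell)=0$ has an analytic solution $p(t)$ near $t_0$, with $p(t_0)=b$.

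Let $\mu$ be ergodic with $\lambda=\lambda(\mu)<\infty$. If $\mu(Y)>0$, then (G) and the formulas of Abramov and Kac give $h(\mu)-t\lambda\le p(t)$. Equality holds exactly for the projection of the Gibbs measure. If $\mu(Y)=0$, then
\[
h(\mu)-t\lambda\le b-(1-\gamma)(t_0\lambda+b)+|t-t_0|\lambda .
\]
Since $t_0\lambda+b\ge c_0$, this is at most $b-(1-\gamma)c_0/2$ for $t$ near $t_0$. So $P_T=p$ near $t_0$, and the equilibrium state is unique. It has full support by (iv).

This measure is carried by a tower over a Gibbs measure on a full shift, with exponential tails and aperiodic return time. A H\"older observable is exponentially close to a function of $x_{[-n,n]}$. Exponential decay of correlations follows from Young's theorem \cite[Theorem 3]{Y99} and the reduction to one-sided towers in \cite[Section 4]{Y98}.\qed

\subsection{Proof of Theorem~\ref{thm:flow}}

Let $t_0\in(0,1)$ and $u_0=P(t_0)\ge(1-t_0)\chi_L>0$. By \eqref{eq:count} and Jensen's inequality, $\bar p(t_0,\cdot)$ is finite on $(0,\infty)$ and tends to $-\infty$. So $u_0<\infty$. This function is convex, positive for $u<u_0$ and non-positive at $u_0$. Thus $\bar p(t_0,u_0)=0$, and Proposition~\ref{prop:induce} applies. As $|\Psi|\le\|\psi\|R$, the equation
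\[
\cP(-t\cJ+\Psi-pR)=0
\]
has a solution $p(t,\psi)$, analytic near $(t_0,0)$, with $p(t_0,0)=u_0$.

Let $\nu$ be ergodic with $\chi(\nu)<\infty$. If its orbits visit $Y$, then $h(\nu)-t\chi(\nu)+\int\psi\,d\nu\le p(t,\psi)$, with equality exactly for the suspension of the Gibbs measure. Otherwise $h(\nu)\le\gamma(t_0\chi(\nu)+u_0)$, and for $t\ge\gamma t_0$ the left side is at most $\gamma u_0+\|\psi\|$. This is less than $p(t,\psi)$ near $(t_0,0)$. So $P(t)=p(t,0)$, and we obtain analyticity, uniqueness and full support.

\emph{The EKP inequality.} We have $p(t_0,\psi)\ge u_0+\int\psi\,d\nu_{t_0}$, which identifies the derivative in $\psi$ at $0$. Hence $p(t_0,s\psi)\le u_0+s\int\psi\,d\nu_{t_0}+Cs^2$ for $\|\psi\|=1$ and $|s|\le s_0$. For any $\nu$, with $\Delta=u_0-h(\nu)+t_0\chi(\nu)$, this gives
\[
s\Big(\int\psi\,d\nu-\int\psi\,d\nu_{t_0}\Big)\le\Delta+Cs^2 .
\]
If $0<\Delta\le s_0^2$, take $s=\pm\sqrt\Delta$. For larger $\Delta$ the inequality is trivial, and for $\Delta=0$ we have $\nu=\nu_{t_0}$.

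\emph{Mixing.} We use Babillot's form of the Hopf argument. If $\nu_{t_0}$ is not mixing, then by \cite[Lemma 1]{Ba} there are a continuous $f$ and times $s_n\to\infty$ such that $f\circ F_{s_n}$ and $f\circ F_{-s_n}$ converge weakly to the same non-constant function $H$. By the Banach--Saks theorem, along subsequences the Ces\`aro means of both converge to $H$ almost everywhere. For $x\in Y$ let $H_x(s)=H(F_sx)$.

We have $d\tau=T^*(\sin\vf\,dr)-\sin\vf\,dr$. So two points $x,y$ of one curve $W^s$ (or $W^u$) have forward (or backward) asymptotic trajectories after the time shift $-\int_x^y\sin\vf\,dr$, the integral being taken along the curve. For such $x,y$ in a set of full measure, $H_y$ is the corresponding translate of $H_x$.

The Gibbs measure is equivalent to the product of its past and future marginals. Almost every pair $x,y\in Y$ thus spans a quadrilateral, bounded by arcs of $W^u(x)$, $W^s(y)$, $W^u(y)$ and $W^s(x)$, with all four corners in this set. By Green's formula, the area of the quadrilateral for $\cos\vf\,dr\,d\vf$ is a period of $H_x$. This area is positive and tends to $0$ as $y\to x$ in the shift. So $H_x$ is almost everywhere constant, for almost every $x$. By ergodicity $H$ is constant, a contradiction.\qed

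\subsection{Proof of Theorem~\ref{thm:trans}}

(a) Lemma~\ref{lem:thick} gives $h(\nu)\le\chi(\nu)$. An ergodic measure has $\chi=0$ exactly when it is collisionless, and the corridors carry such measures. If an ergodic measure has $0<h=\chi<\infty$, it is the suspension of an equilibrium state of $T$ at $t=1$. By Theorem~\ref{thm:map} it is $\nu_L$.

(b) Take $Y$ as in Proposition~\ref{prop:expand} and $t=1-\eps\in(\gamma,1)$. Ergodic measures which do not visit $Y$ have $h-t\chi\le0$. For small $\eps$, the continuous function $u\mapsto\cP(-t\cJ-uR)$ is positive at $\eps\chi_L/2$ and negative at $2\eps\chi_L$. So it has a zero $u$ between these values. As in the previous proof, $P(t)=u$. Proposition~\ref{prop:expand} now reads
\[
u=\eps\chi_L+Au^2\log(1/u)(1+o(1))+O(\eps^2).
\]
Hence $u\sim\eps\chi_L$, and substituting this back gives (b).

(c) Put $c=A\chi_L^2$. We have $\eps\chi(\nu)-\Delta\le P(1-\eps)$, so by (b)
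\[
\chi(\nu)-\chi_L\le\Delta/\eps+c\,\eps\log(1/\eps)(1+o(1)).
\]
If $\Delta=0$, let $\eps\to0$. Otherwise take $\eps^2=2\Delta/(c\log(1/\Delta))$. The right side becomes $(1+o(1))\sqrt{2c\Delta\log(1/\Delta)}$ as $\Delta\to0$, as required.

Since $P$ is convex, the expansion in (b) can be differentiated. For $\nu=\nu_{1-\eps}$ we have $\chi(\nu)=-P'(1-\eps)$, and therefore
\begin{equation}\label{eq:param}
\chi(\nu)-\chi_L\sim2c\,\eps\log(1/\eps),\qquad\Delta=\eps\chi(\nu)-P(1-\eps)\sim c\,\eps^2\log(1/\eps).
\end{equation}
This gives the last statement.\qed

\section{Application to the Lyapunov spectrum}\label{sec:appl}

Let $\mathcal H(a)=\sup\{h(\nu):\chi(\nu)=a\}$, so that $\mathcal H(a)-a$ is a restricted pressure in the sense of \cite{RS,ITT}. Convex combinations of $\nu_L$ and a collisionless measure show that $\mathcal H(a)=a$ on $[0,\chi_L]$. For $a=\chi(\nu_t)$ the supremum is attained by $\nu_t$ and by no other measure. By \eqref{eq:param} and continuity, these values of $a$ cover an interval to the right of $\chi_L$, and
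\[
\mathcal H(\chi_L+x)=\chi_L+x-\frac{x^2}{4A\chi_L^2\log(1/x)}(1+o(1))\qquad\text{as }x\downarrow0 .
\]
So the spectrum leaves its linear part more slowly than any parabola. For example, consider discs of radius $\varrho\in[\sqrt2/4,1/2)$ centred on $\Z^2$. There are two corridors, each of period $1$ and width $1-2\varrho$, and the formula holds with
\[
A=\frac{2(1-2\varrho)^2}{\pi(1-\pi\varrho^2)} .
\]

\end{document}
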